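\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lag}{{\rm L}}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}

\title[Hard edge universality for Bures and Cauchy ensembles]{Hard edge universality for the Bures measure and the Cauchy two-matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For linear potentials, the smallest eigenvalues of the Cauchy two-matrix model and of the Bures ensemble are described by Meijer G-kernels. Bertola, Gekhtman and Szmigielski conjectured that the first of these limits is universal. Forrester and Kieburg conjectured the same for the second, including the fixed trace Bures measure. We prove both conjectures. The confining potentials need only be continuous, and Lipschitz near the origin. They enter through a single constant $\kappa\geq0$. If $\kappa>0$, all correlation functions converge locally uniformly to the Meijer G-limit, and if $\kappa=0$ the hard edge scale contains no eigenvalues. The proof couples the eigenvalues one by one to those for the linear potential. It also gives hard edge universality for $\beta$-ensembles with any $\beta>0$ and for the Cauchy chain of three matrices.
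\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An unknown quantum state is often modelled by a random density operator, and a standard choice for its distribution is the volume measure of the Bures metric. The $N$ eigenvalues then have the joint probability density~\cite{Hall}
\begin{equation}\label{fixed}
p^{\rm fixed}(z)\propto\delta\Big(1-\sum_{j=1}^Nz_j\Big)\prod_{j=1}^Nz_j^a\prod_{i<j}\frac{(z_j-z_i)^2}{z_j+z_i},\qquad z_j>0,
\end{equation}
with $a=-1/2$. We allow any $a>-1$. Replacing the trace condition by a confining potential $V$ gives the Bures ensemble
\begin{equation}\label{Bures}
p^{\rm B}(x)\propto\prod_{j=1}^Nx_j^a\e^{-NV(x_j)}\prod_{i<j}\frac{(x_j-x_i)^2}{x_j+x_i}.
\end{equation}
Its two-species counterpart is the Cauchy two-matrix model~\cite{BGS09},
\begin{equation}\label{Cauchy}
p^{\rm C}(x,y)\propto\prod_{j=1}^Nx_j^ay_j^b\e^{-NV_1(x_j)-NV_2(y_j)}\,\frac{\prod_{i<j}(x_j-x_i)^2(y_j-y_i)^2}{\prod_{i,j}(x_i+y_j)},
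\end{equation}
where $a,b,a+b>-1$. Near the origin the attraction in the denominators is as singular as the level repulsion, so the smallest eigenvalues do not follow the Bessel kernel.

For $V_1(x)=V_2(x)=x$, Bertola, Gekhtman and Szmigielski~\cite{BGS14} found the hard edge limit of Eq.~\eqref{Cauchy}, the Meijer G-field. They conjectured that it appears on the scale $N^{-3}$ for general potentials analytic near the origin~\cite[Conjecture 2.1]{BGS14}. Forrester and Kieburg~\cite{FK} expressed the Pfaffian correlations of Eq.~\eqref{Bures} with $V(x)=x$ through the kernels of Eq.~\eqref{Cauchy}, and thereby obtained the hard edge limit of the Bures ensemble. They predicted that this limit persists for other potentials and for the measure~\eqref{fixed}, see~\cite[Sections 4 and 5]{FK}.

To our knowledge both questions have remained open. The Riemann--Hilbert analysis for general potentials in Ref.~\cite{BGS13} requires the spectra to stay away from the origin. Bertola and Bothner~\cite{BB} extended the conjecture to Cauchy chains of any length, and proved the limit for three matrices with linear potentials. Later results on deformations~\cite{FL}, gap probabilities~\cite{WW} and spectral moments~\cite{WHW} also rest on the Laguerre weight. Meijer G-kernels are known to be universal in Muttalib--Borodin ensembles, see e.g.~\cite{KM}, but these have a different interaction. Even for $\beta$-ensembles, where the attraction is absent, hard edge universality beyond the classical values of $\beta$~\cite{KV,DGKV} has been obtained for polynomials with $V(x^2)$ uniformly convex. This is due to Rider and Waters~\cite{RW} for $\beta\geq1$, and the preprint~\cite{Kwak} treats the same potentials with $\beta>0$.

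Here we prove the two conjectures. Call a potential \emph{admissible} if
\begin{equation}\label{admissible}
\begin{gathered}
V\text{ is continuous on }[0,\infty)\text{ and Lipschitz near }0,\\
V(x)/\ln x\to\infty\quad\text{as }x\to\infty.
\end{gathered}
\end{equation}
We assume neither analyticity nor convexity, and nothing about the number of cuts. For admissible potentials we show that the limiting fraction of eigenvalues in $[0,x]$ is $(c+o(1))x^{1/3}$ as $x\to0$, with $0\leq c<\infty$. If $c>0$, the correlation functions of the points
\[
\kappa N^3x_j,\qquad\kappa=\Big(\frac{2\pi c}{3\sqrt3}\Big)^3,
\]
converge locally uniformly to the limits of Refs.~\cite{FK,BGS14}. This is the case whenever each potential has a global minimum at the origin. If $c=0$, no eigenvalue remains on the scale $N^{-3}$, so the condition $c>0$ is also necessary. For Eq.~\eqref{fixed} the limit holds for the points $N^4z_j/2$. These statements form theorem~\ref{thm:hard}.

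They are derived from a coupling, theorem~\ref{thm:coupling}, which holds for a larger family of log-gases. Up to an event of probability $\e^{-\gamma N^2}$, each of the lowest $\delta N$ particles is matched with the corresponding particle for the linear potential, so that their ratio is close to $\kappa$. The mechanism is as follows. If all higher particles are frozen, the force on the lowest ones is dominated by the nearest frozen particles, and the macroscopic density locates those accurately enough. An inequality between forces then becomes an inequality between positions by total positivity.

Several ingredients are borrowed. Total positivity of ordered eigenvalue densities and the resulting stochastic orderings are classical, see Preston~\cite{Preston} and Karlin and Rinott~\cite{KR}, and Ref.~\cite{BKM} for $\beta$-ensembles. Comparing log-gases after freezing the exterior particles is an idea of Bourgade, Erd\H{o}s and Yau~\cite{BEY}. Enclosing a general ensemble between two solvable ones is in the spirit of Lubinsky's method~\cite{Lubinsky}. The new point is that, at a hard edge, a small dilation of the solvable ensemble already orders the forces pointwise. No estimate below the macroscopic scale is then needed for the comparison.

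Section~\ref{sec:recall} collects the results for linear potentials that we use. In section~\ref{sec:relation} we construct the coupling, and in section~\ref{sec:hard} we deduce the scaling limits. Section~\ref{sec:outlook} lists what remains open. The propositions are proved in the appendices.

\section{Recalling the case of linear potentials}\label{sec:recall}

In this section all potentials equal $x$, and we use the variables $X_j=Nx_j$, $Y_j=Ny_j$, in which the weights are $X^a\e^{-X}$ and $Y^b\e^{-Y}$. Averages are denoted by $\E^{\rm C}_{N,a,b}$ and $\E^{\rm B}_{N,a}$. Throughout the paper, correlation functions are the densities of the factorial moment measures. For the Cauchy two-matrix model each argument carries a species label $s\in\{1,2\}$.

\subsection{The Cauchy two-matrix model}

The average of $\prod_j(x-X_j)$ is a bi-orthogonal polynomial, which is proportional to a ${}_2F_2$ function~\cite{BGS14}, \cite[Section 2.2]{FK}. Dividing by its value at $x=0$ gives
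\begin{equation}\label{charpol}
\E^{\rm C}_{n,a+1,b}\prod_{j=1}^n\Big(1+\frac{u}{X_j}\Big)={}_2F_2\left(\left.{-n,\ a+b+n+1\atop a+b+1,\ a+1}\right|-u\right).
\end{equation}
The points $N^2X_j$ and $N^2Y_j$ form a determinantal process. By~\cite[Theorem 2.2]{BGS14} its four kernels converge, locally uniformly on $(0,\infty)^2$, to
\begin{equation}\label{kernel}
\begin{split}
K^{(a,b)}_{st}(\xi,\eta)={}&\int_0^1G^{s,0}_{0,3}\left(\left.{-\atop a,0,-b}\right|u\xi\right)G^{3-t,0}_{0,3}\left(\left.{-\atop b,0,-a}\right|u\eta\right)du\\
&-\frac{\delta_{s2}\delta_{t1}}{\xi+\eta},
\end{split}
\end{equation}
where $G$ is the Meijer G-function. The limiting correlation functions are
\begin{equation}\label{rhoC}
\rho^{\rm C}_{s_1,\dots,s_k}(\xi_1,\dots,\xi_k)=\det\big[K^{(a,b)}_{s_is_j}(\xi_i,\xi_j)\big]_{i,j=1}^k.
\end{equation}

\subsection{The Bures ensemble}

By~\cite[Proposition 3.1]{FK}, which builds on Ref.~\cite{BGS09}, every bounded measurable $f$ satisfies
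\begin{equation}\label{square}
\Big(\E^{\rm B}_{N,a}\prod_j(1+f(X_j))\Big)^2=\E^{\rm C}_{N,a,a+1}\prod_j(1+f(X_j))(1+f(Y_j)).
\end{equation}
Taking logarithms shows that a connected correlation function of the Bures ensemble is one half of that of the two-matrix model, summed over the labels. The connected parts of a determinant are its cycles. Hence the correlation functions of the points $N^2X_j$ converge locally uniformly to
\begin{equation}\label{rhoB}
\rho^{\rm B}_k(\xi)=\sum_{s\in\{1,2\}^k}\sum_{\pi\in S_k}\frac{{\rm sgn}\,\pi}{2^{{\rm cyc}(\pi)}}\prod_{i=1}^kK^{(a,a+1)}_{s_is_{\pi(i)}}(\xi_i,\xi_{\pi(i)}),
\end{equation}
where ${\rm cyc}(\pi)$ is the number of cycles of $\pi$. This is the limit which is put into Pfaffian form in~\cite[Corollary 4.1]{FK}.

\section{Relationship between general and linear potentials}\label{sec:relation}

Our comparison uses no determinantal or Pfaffian structure, so we carry it out for a family of log-gases which contains both models.

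\subsection{Setting of the log-gas}

Fix $\beta>0$ and a symmetric irreducible $p\times p$ matrix $A$ with non-negative entries and row sums at most $2$. We assume that its largest eigenvalue is
\[
\lambda=2\cos\pi\theta<2,\qquad0<\theta\leq\tfrac12.
\]
For $p=1$ any $A\in[0,2)$ is allowed. Let $v$ be the positive eigenvector belonging to $\lambda$, normalized by $\max_sv_s=1$.

For $n=(n_1,\dots,n_p)$ consider particles $0<x_{s,1}<\dots<x_{s,n_s}$ of the species $s=1,\dots,p$, and put
\begin{equation}\label{D}
D_n(x)=\prod_{s,i}x_{s,i}^{a_s}\ \prod_s\prod_{i<j}(x_{s,j}-x_{s,i})^\beta\prod_{\{(s,i),(t,j)\}}(x_{s,i}+x_{t,j})^{-\beta A_{st}/2}.
\end{equation}
The last product runs over unordered pairs of distinct particles, and $D_n=0$ if the ordering is violated. We require the degree of homogeneity of $D_n(x)\,dx$ to be positive,
\begin{equation}\label{Q}
Q(n)=\sum_s(a_s+1)n_s+\frac\beta2\sum_sn_s(n_s-1)-\frac\beta4\sum_{s,t}A_{st}n_s(n_t-\delta_{st})>0,
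\end{equation}
for all $n\in\mathbb N_0^p\setminus\{0\}$. Given admissible potentials $V_1,\dots,V_p$, the log-gas has $N$ particles of each species and the density
\begin{equation}\label{gas}
\frac1{Z_N}D_{(N,\dots,N)}(x)\exp\Big[-\frac{\beta N}2\sum_{s,i}V_s(x_{s,i})\Big].
\end{equation}

There are three main examples.
\begin{itemize}
\item The Bures ensemble has $p=1$, $\beta=2$, $A=1$ and $\theta=1/3$.
\item The $\beta$-ensemble has $p=1$, $A=0$ and $\theta=1/2$.
\item The Cauchy chain has $\beta=2$, $A_{st}=\delta_{|s-t|,1}$ and $\theta=1/(p+1)$. The case $p=2$ is Eq.~\eqref{Cauchy}, with $v=(1,1)$.
\end{itemize}
In the first two cases condition~\eqref{Q} means $a_1>-1$. For the chain it follows from the usual assumption $a_k+\dots+a_l>-1$ for $k\leq l$. Indeed, with $n_0=n_{p+1}=0$ we have $Q(n)=\sum a_sn_s+\frac12\sum(n_s-n_{s-1})^2$. The vector $n$ is a sum of $m=\frac12\sum|n_s-n_{s-1}|$ indicators of intervals, so the first term exceeds $-m$, while the second is at least $m$.

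\subsection{The macroscopic density near the origin}

Consider vectors $\mu=(\mu_1,\dots,\mu_p)$ of probability measures on $[0,\infty)$ with $\int V_s\,d\mu_s<\infty$ and finite logarithmic energy, and set
\begin{equation}\label{energy}
\begin{split}
E(\mu)={}&\sum_s\Big[\int V_s\,d\mu_s-\iint\ln|x-y|\,d\mu_s(x)d\mu_s(y)\Big]\\
&+\frac12\sum_{s,t}A_{st}\iint\ln(x+y)\,d\mu_s(x)d\mu_t(y).
\end{split}
\end{equation}
The following statement is of a standard type, cf.~\cite{BG,BKMW}. Since the attraction is singular at the origin, we give a proof in appendix~\ref{app:macro}.

\begin{proposition}\label{prop:macro}
The constant $Z_N$ is finite. The functional $E$ has a unique minimizer $\mu$, and its components have compact support and no atoms. Put $F_s(x)=\mu_s([0,x])$ and $F_{N,s}(x)=\#\{i:x_{s,i}\leq x\}/N$. For every $\varepsilon>0$ there is a $\gamma>0$ such that, for large $N$,
\[
\Prob\Big(\max_s\sup_x|F_{N,s}(x)-F_s(x)|\geq\varepsilon\Big)\leq\e^{-\gamma N^2}.
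\]
\end{proposition}

The behaviour of $\mu$ at the origin need not be assumed. It is determined in appendix~\ref{app:origin}.

\begin{proposition}\label{prop:origin}
There is a constant $c\in[0,\infty)$ such that
\begin{equation}\label{c}
\lim_{x\to0}x^{-\theta}F_s(x)=c\,v_s,\qquad s=1,\dots,p.
\end{equation}
If $V_s(x)\geq V_s(0)$ for all $s$ and $x$, then $c>0$.
\end{proposition}

We mark the Laguerre case $V_1(x)=\dots=V_p(x)=x$ by the superscript $\Lag$. Since $c^\Lag>0$, we can define
\begin{equation}\label{kappa}
\kappa=(c/c^\Lag)^{1/\theta}.
\end{equation}
For $\beta$-ensembles the Marchenko--Pastur law gives $c^\Lag=2/\pi$. For the Bures ensemble, and for both species of the Cauchy two-matrix model, $\mu_s^\Lag$ has the known density~\cite{SZ,BGS14}
\begin{equation}\label{density}
\frac1{\sqrt3\,\pi}\sinh\Big(\frac23\,{\rm arcosh}\,\frac{x_+}x\Big),\qquad0<x<x_+=\frac{3\sqrt3}2,
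\end{equation}
so that $c^\Lag=3\sqrt3/(2\pi)$. We check this normalization at the end of appendix~\ref{app:origin}.

\subsection{Going from the macroscopic to the microscopic scale}

Any probability density on $(0,\infty)^d$ can be sampled from independent uniform variables $U_1,\dots,U_d$. One takes as the $k$-th coordinate the $U_k$-quantile of its conditional law given the earlier coordinates. We call this standard construction \emph{sequential sampling}. It commutes with dilations. The next proposition is a classical consequence of total positivity~\cite{Preston,KR}, and appendix~\ref{app:order} derives it in the form we need.

\begin{proposition}\label{prop:order}
Let $x$ and $\tilde x$ be sampled sequentially, with the same uniform variables, from probability densities proportional to $D_n(x)\prod_{s,i}w_s(x_{s,i})$ and $D_n(x)\prod_{s,i}\tilde w_s(x_{s,i})$. Suppose that the non-negative weights satisfy
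\begin{equation}\label{ratio}
\tilde w_s(x)w_s(y)\leq\tilde w_s(y)w_s(x)\qquad\text{for }0<y<x.
\end{equation}
Then almost surely $\tilde x_{s,i}\leq x_{s,i}$ for all $s$ and $i$.
\end{proposition}

We can now prove the result on which all the scaling limits rest.

\begin{theorem}\label{thm:coupling}
Let $x$ be the gas~\eqref{gas} with admissible potentials, and let $x^\Lag$ be the Laguerre gas with the same $\beta$, $A$ and $a_s$. For every $\varepsilon>0$ there are $\delta,\gamma>0$ such that, for all large $N$, the two gases can be coupled with
\begin{equation}\label{coupling}
\Prob\bigg(\max_s\max_{i\leq\delta N}\Big|\frac{x^\Lag_{s,i}}{x_{s,i}}-\kappa\Big|>\varepsilon\bigg)\leq\e^{-\gamma N^2}.
\end{equation}
\end{theorem}

\begin{proof}
We first compare any two gases $x$ and $\tilde x$ which differ only in their admissible potentials, and whose constants~\eqref{c} satisfy $c<\tilde c$. Fix $c<c_1<c_2<\tilde c$ and put $r_k(u)=(u/c_k)^{1/\theta}$, so that $r_2<r_1$. By proposition~\ref{prop:origin} there is a $u_0\in(0,1)$ with
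\begin{equation}\label{strict}
F_s(r_1(u))<v_su<\tilde F_s(r_2(u)),\qquad0<u\leq u_0.
\end{equation}
We take $u_0$ so small that all potentials have a common Lipschitz constant $L$ on $[0,r_0]$, where $r_0=r_1(u_0)$.

Let $\delta>0$ satisfy $2\delta\leq u_0$ and $r_2(2\delta)\leq r_0/2$. Put $n_s=\lfloor\delta v_sN\rfloor$ and $u_{s,j}=j/(v_sN)$. We call the particles with $j\leq n_s$ \emph{inner}. The others, for which $u_{s,j}>\delta$, are \emph{outer}, and we denote their positions by $y_{s,j}$ and $\tilde y_{s,j}$. On $[\delta,u_0]$ the inequalities~\eqref{strict} hold with a uniform margin. So by proposition~\ref{prop:macro}, outside an event of probability at most $\e^{-\gamma N^2}$ with $\gamma=\gamma(\delta)>0$,
\begin{equation}\label{good}
\begin{aligned}
&\tilde y_{s,j}\leq r_2(u_{s,j})<r_1(u_{s,j})\leq y_{s,j}&&\text{if }\delta<u_{s,j}\leq u_0,\\
&y_{s,j}\geq r_0&&\text{if }u_{s,j}>u_0.
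\end{aligned}
\end{equation}

Given the outer particles, the inner ones have a density proportional to $D_n\prod w_s$. The weight $w_s$ is positive exactly on $(0,y_{s,n_s+1})$. On the part of this interval below $r_0$ it is locally Lipschitz, and almost everywhere $(\ln w_s)'=-\beta N\varphi_s/2$ with the force
\[
\varphi_s(x)=V_s'(x)+\frac1N\sum_{j>n_s}\frac2{y_{s,j}-x}+\frac1N\sum_t\sum_{j>n_t}\frac{A_{st}}{y_{t,j}+x}.
\]
The same holds with tildes.

Assume Eq.~\eqref{good} and let $0<x<\tilde y_{s,n_s+1}$. For large $N$ this implies $x\leq r_2(2\delta)\leq r_0/2$ and $x<y_{s,n_s+1}$. We estimate $\tilde\varphi_s(x)-\varphi_s(x)$ term by term.
\begin{itemize}
\item The potentials contribute at least $-2L$.
\item The particles with $u_{t,j}>u_0$ contribute a non-negative amount to $\tilde\varphi_s$ and at most $4/r_0+2/r_0$ to $\varphi_s$.
\item Each term with $\delta<u_{t,j}\leq u_0$ is at least as large in $\tilde\varphi_s$ as in $\varphi_s$.
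\item For large $N$ at least $\delta v_sN/2$ indices satisfy $\delta<u_{s,j}\leq2\delta$, and for each of them
\[
\frac1{\tilde y_{s,j}-x}-\frac1{y_{s,j}-x}\geq\frac1{\tilde y_{s,j}}-\frac1{y_{s,j}}\geq\frac{c_2^{1/\theta}-c_1^{1/\theta}}{(2\delta)^{1/\theta}}.
\]
\end{itemize}
Altogether,
\begin{equation}\label{key}
\tilde\varphi_s(x)-\varphi_s(x)\geq v_s2^{-1/\theta}\big(c_2^{1/\theta}-c_1^{1/\theta}\big)\,\delta^{1-1/\theta}-2L-\frac6{r_0}.
\end{equation}
Since $\theta<1$, and $L$ and $r_0$ do not depend on $\delta$, the right hand side is positive for all sufficiently small $\delta$. Then $w_s/\tilde w_s$ increases on $(0,\tilde y_{s,n_s+1})$, and $\tilde w_s$ vanishes beyond this interval. This is condition~\eqref{ratio}. Hence, on the event~\eqref{good}, sequential sampling with common uniform variables gives $\tilde x_{s,i}\leq x_{s,i}$ for all inner particles.

Now note that $x^\Lag/k$ is the gas with the potentials $kx$, and that its constant~\eqref{c} is $c^\Lag k^\theta$. The comparison therefore applies to the pair $(x,\,x^\Lag/(\kappa+\varepsilon))$. If $\kappa>\varepsilon$, it also applies to the pair $(x^\Lag/(\kappa-\varepsilon),\,x)$. Choose one $\delta$ that is small enough for both. Sample the outer particles of $x$ and $x^\Lag$ independently, and then their inner particles sequentially with common uniform variables. Because sequential sampling commutes with dilations, this one coupling realizes both comparisons. Outside the two exceptional events we get
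\[
(\kappa-\varepsilon)x_{s,i}\leq x^\Lag_{s,i}\leq(\kappa+\varepsilon)x_{s,i},\qquad i\leq n_s,
\]
where the first inequality is trivial if $\kappa\leq\varepsilon$. It remains to replace $\delta$ by $\delta\min_sv_s$ and to decrease $\gamma$.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $\kappa>0$, and put $\xi=\kappa N^{1/\theta}x$ and $\xi^\Lag=N^{1/\theta}x^\Lag$. If the $k$ smallest points of each species of $\xi^\Lag$ converge jointly in law, then those of $\xi$ converge to the same limit. The same is true for convergence in law as point processes on $p$ copies of $(0,\infty)$.
\end{corollary}

\begin{proof}
The first claim follows directly from Eq.~\eqref{coupling}. For the second, let $f_1,\dots,f_p$ be continuous with compact support in $(0,\infty)$. By proposition~\ref{prop:macro}, with probability tending to one, the indices $i>\delta N$ contribute neither to $\sum f_s(\xi_{s,i})$ nor to $\sum f_s(\xi^\Lag_{s,i})$. On the good event of Eq.~\eqref{coupling} the two sums then differ by at most $\omega(\varepsilon)$ times the number of points of $\xi^\Lag$ in a fixed compact set, where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. That number is tight by assumption.
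\end{proof}

\section{Universal Hard Edge Scaling Limit}\label{sec:hard}

We return to the three densities of the introduction. Their rescaled eigenvalues are
\begin{equation}\label{scaling}
\xi=\kappa N^3x\quad\text{for Eqs.~\eqref{Bures} and \eqref{Cauchy}},\qquad\xi=\tfrac12N^4z\quad\text{for Eq.~\eqref{fixed}},
\end{equation}
where $\kappa=(2\pi c/(3\sqrt3))^3$ by Eqs.~\eqref{kappa} and \eqref{density}. Both species of Eq.~\eqref{Cauchy} are rescaled by the same $\kappa$, also when $V_1\neq V_2$. To pass from convergence in law to convergence of the correlation functions we use three estimates, proved in appendix~\ref{app:estimates}.

\begin{proposition}\label{prop:estimates}
Consider Eq.~\eqref{fixed}, or Eq.~\eqref{Bures} or \eqref{Cauchy} with admissible potentials and $\kappa>0$. Put $S(\xi)=\sum_{s,i}(1+\xi_{s,i})^{-1}$.
\begin{enumerate}
\item[(a)] $\sup_N\E\,\e^{hS(\xi)}<\infty$ for every $h>0$.
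\item[(b)] For every $k$ and $R\geq2$, the $k$-point correlation functions of $\xi$ are bounded and Lipschitz on $[1/R,R]^k$, uniformly for large $N$.
\item[(c)] $\lim_{\varepsilon\to0}\limsup_{N\to\infty}\Prob(\min_s\xi_{s,1}\leq\varepsilon)=0$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:hard}
Consider the Bures ensemble~\eqref{Bures} or the Cauchy two-matrix model~\eqref{Cauchy} with admissible potentials.
\begin{enumerate}
\item[(i)] Let $\kappa>0$, which holds in particular if each potential has a global minimum at $0$. Then for every $k$ the $k$-point correlation functions of the points~\eqref{scaling} converge, locally uniformly on $(0,\infty)^k$, to Eq.~\eqref{rhoB} or Eq.~\eqref{rhoC}, respectively. The $k$ smallest points of each species converge jointly in law, in $(0,\infty]$, to those of the limiting process.
\item[(ii)] If $\kappa=0$, then $N^3$ times the smallest eigenvalue tends to infinity in probability.
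\end{enumerate}
The conclusions of {\rm(i)}, with the limit~\eqref{rhoB}, also hold for the points $N^4z_j/2$ of the fixed trace Bures measure~\eqref{fixed}.
\end{theorem}

\begin{proof}
In the Laguerre case the correlation functions converge by section~\ref{sec:recall}. By part (a) of proposition~\ref{prop:estimates} and the method of moments, $\xi^\Lag$ converges in law to the unique point process with the limiting correlation functions. Corollary~\ref{cor:transfer} gives the same limit for all admissible potentials with $\kappa>0$.

For the fixed trace measure we use the usual radial decomposition, cf.~\cite{LZ}. Since $D_N$ is homogeneous, the Laguerre Bures ensemble can be written as $x^\Lag=\mathcal Tz$, where $z$ has the law~\eqref{fixed} and is independent of the trace $\mathcal T$. The variable $N\mathcal T$ is Gamma distributed with shape $N(a+1)+N(N-1)/2$. Thus
\begin{equation}\label{radial}
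\xi^\Lag=\frac{2\mathcal T}N\cdot\frac{N^4z}2,\qquad\frac{2\mathcal T}N\to1\ \text{in probability},
\end{equation}
and $N^4z/2$ has the same limit in law.

In all these cases (a) gives uniform integrability, so the factorial moment measures converge vaguely. By (b) and the Arzel\`a--Ascoli theorem their densities converge locally uniformly. By (c) no point escapes to the origin. Hence the point processes converge on $[0,\infty)$, and so do their smallest points.

If $\kappa=0$, Eq.~\eqref{coupling} gives $N^3x_{s,1}\geq\xi^\Lag_{s,1}/\varepsilon$ with probability tending to one, for every $\varepsilon>0$. Now (ii) follows from (c) for $\xi^\Lag$.
\end{proof}

Corollary~\ref{cor:transfer} applies to any other gas whose Laguerre limit is known. For $p=1$, $A=0$ and $a_1=\beta(\alpha+1)/2-1$, Ram\'irez and Rider~\cite[Theorem 1]{RR} proved that $N^2(x_1^\Lag,\dots,x_k^\Lag)$ converges in law to the $k$ lowest eigenvalues of the stochastic Bessel operator $\mathfrak G_{\beta,\alpha}$, for all $\beta>0$ and $\alpha>-1$. This gives the following extension of the eigenvalue universality of Refs.~\cite{RW,Kwak}.

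\begin{corollary}
Let $\beta>0$ and $\alpha>-1$, and let $V$ be admissible with $c>0$. Under the density proportional to
\[
\prod_{i<j}|x_j-x_i|^\beta\prod_jx_j^{\beta(\alpha+1)/2-1}\e^{-\beta NV(x_j)/2},
\]
the $k$ smallest of the points $(\pi cN/2)^2x_j$ converge jointly in law to the $k$ lowest eigenvalues of $\mathfrak G_{\beta,\alpha}$.
\end{corollary}

For the Cauchy chain with $p=3$, Bertola and Bothner~\cite{BB} proved that there is a $c_0>0$ for which the suitably conjugated kernels of $N^4x^\Lag/c_0$ converge, locally uniformly on $(0,\infty)^2$, to those of their three-level Meijer G-field. By Hadamard's inequality this implies convergence in law of the point processes. We obtain the case $p=3$ of their universality conjecture in the following form.

\begin{corollary}
Consider the Cauchy chain of three matrices with $a_k+\dots+a_l>-1$ for $k\leq l$, admissible potentials and $\kappa>0$. Then $\kappa N^4x/c_0$ converges in law, as a point process on three copies of $(0,\infty)$, to the Meijer G-field of Ref.~\cite{BB}.
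\end{corollary}

\section{Discussion and Outlook}\label{sec:outlook}

The Meijer G-kernels of Refs.~\cite{BGS14,FK} were computed for one weight. We have shown that they describe the hard edge for every admissible potential that leaves eigenvalues on the scale $N^{-3}$, and also for density operators drawn from the Bures measure itself. The only exact solutions required were those for the linear potential.

Three questions are left open. First, we obtain no rate of convergence, because the dependence of $\delta$ on $\varepsilon$ in theorem~\ref{thm:coupling} is not quantified. Second, when $c=0$ the spectrum may still reach the origin, and we do not describe the smallest eigenvalues on their then larger scale. Third, for Cauchy chains with $p\geq4$, corollary~\ref{cor:transfer} reduces convergence in law to the case of linear potentials, which we have not solved. The bulk and soft edge limits proposed in Ref.~\cite{FK} are not addressed here, since the estimate~\eqref{key} relies on the divergence of the density at the origin.

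\appendix

\section{Proof of proposition~\ref{prop:macro}}\label{app:macro}

We follow the scheme of Ref.~\cite{BG}, with a truncation adapted to the origin. We write $x\vee y$ and $x\wedge y$ for the maximum and the minimum.

\emph{The truncated energy.} For $0<\eta\leq1$ define $E_\eta$ by replacing $|x-y|$ and $x+y$ in Eq.~\eqref{energy} with $|x-y|\vee\eta$ and $(x+y)\vee\eta$. The kernels $\frac12(V_s(x)+V_s(y))-\ln(|x-y|\vee\eta)$ and $\ln((x+y)\vee\eta)$ are continuous and bounded below. So $E_\eta$ is defined for all vectors of probability measures and is weakly lower semicontinuous. With $\pi_s(r)=\mu_s\otimes\mu_s(|x-y|<r)$ we have
\[
E_\eta(\mu)=E_1(\mu)+\int_\eta^1\Big[\sum_s\pi_s(r)-\frac12\sum_{s,t}A_{st}\,\mu_s\otimes\mu_t(x+y<r)\Big]\frac{dr}r.
\]
Since $\mu_s\otimes\mu_t(x+y<r)\leq\mu_s([0,r))\mu_t([0,r))\leq\sqrt{\pi_s\pi_t}$, the bracket lies between $(1-\lambda/2)\sum\pi_s$ and $\sum\pi_s$. Hence $E_\eta$ increases to $E$ as $\eta\downarrow0$, where $E=+\infty$ outside the domain of Eq.~\eqref{energy}. Moreover,
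\begin{equation}\label{coercive}
E_\eta(\mu)\geq E_1(\mu)\geq\sum_s\int\big(V_s(x)-2\ln(1+x)\big)\,d\mu_s(x).
\end{equation}
All sublevel sets are therefore compact. It follows that $E$ has a minimizer, and that $\inf_{\mathcal F}E_\eta\uparrow\inf_{\mathcal F}E$ for every closed set $\mathcal F$.

\emph{The minimizer.} Let $\mu$ be a minimizer and put
\[
\Phi_s(x)=V_s(x)-2\int\ln|x-y|\,d\mu_s(y)+\sum_tA_{st}\int\ln(x+y)\,d\mu_t(y).
\]
Varying $\mu_s$ towards normalized restrictions of Lebesgue measure, and of $\mu_s$ itself, gives with $\ell_s=\int\Phi_s\,d\mu_s$
\begin{equation}\label{EL}
\Phi_s\geq\ell_s\ \text{ Lebesgue-a.e.},\qquad\Phi_s=\ell_s\ \ \mu_s\text{-a.e.}
\end{equation}
The support is compact because $\Phi_s(x)\to\infty$ as $x\to\infty$. Finite energy excludes atoms.

The form $I(\nu,\nu')=-\iint\ln|x-y|\,d\nu\,d\nu'$ is positive definite on compactly supported signed measures of total mass zero and finite energy~\cite[Lemma I.1.8]{ST}. Let $\nu$ be the difference of two minimizers, and let $\check\nu_t$ be the reflection of $\nu_t$ in the origin. By the Cauchy--Schwarz inequality, the quadratic part of $E$ satisfies
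\[
\sum_sI(\nu_s,\nu_s)-\frac12\sum_{s,t}A_{st}I(\nu_s,\check\nu_t)\geq\Big(1-\frac\lambda2\Big)\sum_sI(\nu_s,\nu_s).
\]
If $\nu\neq0$, the midpoint of the two minimizers would thus have smaller energy. This proves uniqueness.

\emph{Upper bound.} The quadratic part of $Q$ is positive definite, so Eq.~\eqref{Q} implies $Q(n)\geq q\sum_sn_s$ for some $q>0$. Let $k(x)=\int_0^\eta1_{x\leq r}\,dr/r$. Then $x=(x\vee\eta)\e^{-k(x)}$ and
\[
|x-y|\leq(|x-y|\vee\eta)\,\e^{-k(x\vee y)},\qquad x+y\geq((x+y)\vee\eta)\,\e^{-k(x\vee y)}.
\]
Insert these relations into $D_{(N,\dots,N)}(x)\prod x_{s,i}$. If $n(r)$ counts the particles of each species in $(0,r]$, the exponentials combine to
\[
\exp\Big[-\int_0^\eta Q(n(r))\frac{dr}r\Big]\leq\prod_{s,i}\Big(1\wedge\frac{x_{s,i}}\eta\Big)^q.
\]
The same argument shows that every $D_n$ is integrable on bounded sets. Let $L_N$ be the vector of empirical measures. After adding the diagonal terms, we find that the unnormalized density~\eqref{gas} is at most
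\[
\e^{-\beta N^2E_\eta(L_N)/2}\prod_{s,i}C_\eta\,x_{s,i}^{q-1}(1+x_{s,i})^C.
\]
Split $N^2=N(N-1)+N$ and apply Eq.~\eqref{coercive} to the second part. The resulting one-particle factors are integrable by Eq.~\eqref{admissible}. Therefore $Z_N<\infty$ and
\begin{equation}\label{upper}
Z_N\,\Prob(L_N\in\mathcal F)\leq(C'_\eta)^N\exp\Big[-\frac\beta2N(N-1)\inf_{\mathcal F}E_\eta\Big].
\end{equation}

\emph{Lower bound.} Let $\mu^\epsilon_s$ be the convolution of $\mu_s$ with the uniform law on $[\epsilon,2\epsilon]$. It has a bounded density with compact support in $(0,\infty)$. Jensen's inequality for independent samples from $\mu^\epsilon$ gives
\[
\ln Z_N\geq-\beta N^2E(\mu^\epsilon)/2-O(N\ln N).
\]
By convexity, the convolution does not increase $I(\mu_s,\mu_s)$. The attraction terms are at most those of $\mu$ with the kernel $\ln(x+y+4\epsilon)$. Thus $\limsup_{\epsilon\to0}E(\mu^\epsilon)\leq E(\mu)$, and $\ln Z_N\geq-\beta N^2E(\mu)/2-o(N^2)$.

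Since the $F_s$ are continuous, there is a weak open neighbourhood of $\mu$ on which all distribution functions are uniformly within less than $\varepsilon$ of the $F_s$. Its complement $\mathcal F$ satisfies $\inf_{\mathcal F}E>E(\mu)$. Equation~\eqref{upper} with small $\eta$ completes the proof.

\section{Proof of proposition~\ref{prop:origin}}\label{app:origin}

We combine a monotonicity formula with a blow-up, as is customary for obstacle problems. Normalize $V_s(0)=0$, and let all supports lie in $[0,R]$.

\emph{Step 1: $\ln y$ is $\mu_s$-integrable.} For $0<x\leq R$ put
\[
G_s(x)=\int\ln\frac R{x\vee y}\,d\mu_s(y)=\int_x^RF_s(r)\frac{dr}r,
\]
and regard $F$ and $G$ as column vectors. From $|x-y|\leq x\vee y\leq x+y$ and Eq.~\eqref{EL} we get $((2-A)G)_s\leq C$ almost everywhere with respect to $\mu_s$. Also,
\[
\int_{(0,r]}G_t\,d\mu_s=F_s(r)G_t(r)+\int_0^rF_s(u)F_t(u)\frac{du}u,
\]
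and the last integral is finite because the energies are finite. Integrate the inequality over $(0,r]$ with respect to $\mu_s$ and sum over $s$. As $2-A$ is positive definite, this gives $F(r)^T(2-A)G(r)\leq C\sum_sF_s(r)$. Since $F=-rG'$ and $G(R)=0$, a further integration against $dr/r$ yields
\[
\tfrac12G(x)^T(2-A)G(x)\leq C\sum_sG_s(x).
\]
Hence $G$ is bounded, which is the claim.

\emph{Step 2: the variational conditions at the origin.} By step 1 we may define $g_s=\Phi_s(0)-\ell_s$ and
\begin{equation}\label{W}
W_s(x)=2\int\ln\Big|1-\frac xy\Big|\,d\mu_s(y)-\sum_tA_{st}\int\ln\Big(1+\frac xy\Big)d\mu_t(y).
\end{equation}
The function $W_s$ is upper semicontinuous on $[0,\infty)$, and $W_s(0)=0$. So Eq.~\eqref{EL} gives
\begin{equation}\label{EL2}
W_s\leq V_s+g_s\ \text{ a.e.},\qquad W_s\geq V_s+g_s\ \text{ everywhere on }\supp\mu_s.
\end{equation}
For $r\leq1$ the averages $r^{-1}\int_0^r\ln|1\pm x/y|\,dx$ are bounded in modulus by $C+|\ln y|$, and they vanish as $r\to0$. Hence $r^{-1}\int_0^rW_s\,dx\to0$, and therefore $g_s\geq0$. If $g_s>0$, then $0\notin\supp\mu_s$ by Eq.~\eqref{EL2}.

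\emph{Step 3: a monotonicity formula.} In this step we assume only that $W_s(x)\leq Cx$ a.e.\ on $(0,1)$ for all $s$. For $0<{\rm Re}\,z<1$ one has
\begin{equation}\label{Mellin}
\int_0^\infty\frac{\ln|1-u|}{u^{z+1}}du=\frac{\pi\cos\pi z}{z\sin\pi z},\qquad\int_0^\infty\frac{\ln(1+u)}{u^{z+1}}du=\frac\pi{z\sin\pi z}.
\end{equation}
Put
\[
T(u)=\lambda\ln(1+u)-2\ln|1-u|,\qquad H(u)=\int_0^uT(x)x^{-\theta-1}dx.
\]
The function $T$ is positive on $(0,1)$ and strictly decreasing on $(1,\infty)$, and $H(\infty)=0$ by Eq.~\eqref{Mellin}. Thus $H>0$ on $(0,\infty)$. Furthermore $H(u)=O(u^{1-\theta})$ at $0$ and $H(u)=O(u^{-\theta}\ln u)$ at $\infty$. By step 1 the function
\[
M(r)=\sum_sv_s\int y^{-\theta}H(r/y)\,d\mu_s(y)\geq0
\]
is finite, and $M(\infty)=0$. Using $Av=\lambda v$ and Fubini's theorem we obtain
\begin{equation}\label{mono}
M(r)-M(r')=\sum_sv_s\int_r^{r'}W_s(x)x^{-\theta-1}dx.
\end{equation}
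Take $r'=1$. By assumption the positive parts of the integrands are integrable at $0$. Since $M\geq0$, so are the negative parts. Consequently
\begin{equation}\label{integrable}
\int_0^1|W_s(x)|x^{-\theta-1}dx<\infty,
\end{equation}
and the limit $M(0+)$ exists and is finite. As $H$ has a positive minimum on $[1,2]$, it follows that $\mu_s([r/2,r])\leq Cr^\theta$. Summing over dyadic intervals gives
\begin{equation}\label{growth}
F_s(r)\leq Cr^\theta,\qquad r>0.
\end{equation}

\emph{Step 4: the case that some $g_s>0$.} The species with $g_s>0$ have no mass near $0$. Let $J$ be an irreducible block of the restriction of $A$ to the remaining species. By the Perron--Frobenius theorem its largest eigenvalue is $2\cos\pi\theta'$ with $\theta<\theta'\leq1/2$. For $s\in J$ the terms of Eq.~\eqref{W} with $t\notin J$ are $O(x)$, because either $A_{st}=0$ or $0\notin\supp\mu_t$. So by Eq.~\eqref{EL2}, step 3 applies to the species in $J$ alone. It gives $F_s(r)=O(r^{\theta'})$. Hence Eq.~\eqref{c} holds with $c=0$.

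\emph{Step 5: the case that all $g_s=0$.} Now step 3 applies to the whole system. Define $\mu_s^r(B)=r^{-\theta}\mu_s(rB)$. These measures satisfy Eq.~\eqref{growth} uniformly in $r$. Thus every sequence $r\to0$ has a subsequence along which $\mu_s^r\to\nu_s$ vaguely. By the same bound, the convergence extends to continuous test functions that are $O(|\ln y|)$ at $0$ and $O(1/y)$ at $\infty$. These include $y^{-\theta}H(1/y)$, and $\int\phi(x)\ln|1\pm x/y|\,dx$ for $\phi\in C_c^\infty(0,\infty)$.

The expression~\eqref{W} for $\mu^r$ equals $r^{-\theta}W_s(rx)$. By Eq.~\eqref{integrable} it tends to zero in $L^1_{\rm loc}(0,\infty)$. So the expression~\eqref{W} for $\nu$ vanishes almost everywhere. Let $\sigma_s$ be the image of $y^{-\theta}d\nu_s(y)$ under $u=\ln y$. The masses $\sigma_s([u,u+1])$ are bounded, and we have found that $k*\sigma=0$ for the matrix kernel
\[
k(u)=\e^{-\theta u}\big(2\ln|1-\e^u|-A\ln(1+\e^u)\big).
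\]
This kernel is integrable and decays exponentially. By Eq.~\eqref{Mellin} its Fourier transform is the smooth function
\[
\hat k(\omega)=\frac{\pi\,(2\cos\pi z-A)}{z\sin\pi z},\qquad z=\theta+\imath\omega.
\]
For $\omega\neq0$ the number $\cos\pi z$ is not real, so $\hat k(\omega)$ is invertible. Hence the tempered distribution $\hat\sigma$ is supported at $0$. Each $\sigma_s$ thus has a polynomial density, which must be constant because the masses of unit intervals are bounded. The vector of these constants lies in the kernel of $\lambda-A$, which is spanned by $v$. Therefore $d\nu_s=c\,v_s\theta y^{\theta-1}dy$ for some $c\geq0$.

The test function $y^{-\theta}H(1/y)$ gives
\begin{equation}\label{cM}
M(0+)=c\,\theta\sum_sv_s^2\int_0^\infty H(u)\frac{du}u.
\end{equation}
So $c$ does not depend on the subsequence, and $r^{-\theta}F_s(r)=\mu_s^r((0,1])\to c\,v_s$.

\emph{Step 6: positivity.} Suppose that all $V_s\geq0$, and let $x_0=\min\supp\mu_s$. If $x_0>0$, then $W_s(x_0)<0$ by Eq.~\eqref{W}, which contradicts Eq.~\eqref{EL2}. So $0\in\supp\mu_s$, and thus $g_s=0$, for all $s$. Also $W_s\geq0$ on the support. In each gap of the support the function
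\begin{equation}\label{concave}
xW_s'(x)=2\int\frac x{x-y}\,d\mu_s(y)-\sum_tA_{st}\int\frac x{x+y}\,d\mu_t(y)
\end{equation}
is decreasing, so $W_s$ is a concave function of $\ln x$ there. By monotone convergence it is continuous up to the endpoints of the gap. Hence $W_s\geq0$ in all bounded gaps. In the unbounded gap $xW_s'>2-\sum_tA_{st}\geq0$, so that $W_s>0$. Equation~\eqref{mono} with $r\to0$ and $r'\to\infty$ now gives $M(0+)>0$, and $c>0$ follows from Eq.~\eqref{cM}. This proves the proposition.

\emph{Check of Eq.~\eqref{density}.} The function
\[
\mathcal G(z)=\tfrac13-\tfrac23\cos\big(\tfrac23\arccos(-x_+/z)\big)
\]
is analytic off $[0,x_+]$. It is $O(|z|^{-2/3})$ at $0$ and behaves like $1/z$ at infinity. At $x=x_+/\cosh u$ its boundary values are $\frac13+\frac13\cosh\frac{2u}3\mp\frac\imath{\sqrt3}\sinh\frac{2u}3$, so it is the Stieltjes transform of Eq.~\eqref{density}. Since $\mathcal G(-x)=\frac13-\frac23\cosh\frac{2u}3$, we get $W'(x)=2\,{\rm Re}\,\mathcal G(x)+\mathcal G(-x)=1$ on $(0,x_+]$. Beyond $x_+$ we have $W'<1$, because Eq.~\eqref{concave} decreases. These are the variational conditions for the Bures ensemble with $V(x)=x$, and they are sufficient by convexity. For the Cauchy two-matrix model uniqueness forces $\mu_1=\mu_2$, and on such pairs the energy is twice the Bures energy.

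\section{Proof of proposition~\ref{prop:order}}\label{app:order}

For $x<x'$ and $y<y'$ we have
\begin{align*}
(y-x)(y'-x')-(y'-x)(y-x')&=(x'-x)(y'-y)>0,\\
(x+y')(x'+y)-(x+y)(x'+y')&=(x'-x)(y'-y)>0.
\end{align*}
So each of the factors $k(x,y)=(y-x)_+^\beta$ and $k(x,y)=(x+y)^{-\beta A_{st}/2}$ of $D_n$ satisfies $k(x,y')k(x',y)\leq k(x,y)k(x',y')$. For the first factor, note that the left hand side vanishes unless $x'<y$. Together with Eq.~\eqref{ratio}, this shows that the two normalized densities obey
\begin{equation}\label{lattice}
\tilde f(x)f(y)\leq\tilde f(x\wedge y)f(x\vee y),
\end{equation}
where the minimum and maximum are taken in each coordinate.

We use the four functions theorem of Ahlswede and Daykin in its continuous form~\cite[Theorem 2.1]{KR}. It states that if non-negative measurable functions on $\mathbb R^d$ satisfy $f_1(z)f_2(z')\leq f_3(z\wedge z')f_4(z\vee z')$ for all $z,z'$, then $\int f_1\int f_2\leq\int f_3\int f_4$.

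Suppose that the coordinates sampled so far satisfy $\tilde u\leq u$. Denote the remaining coordinates by $z$, the next one being $z_1$. By Eq.~\eqref{lattice} the theorem applies to
\begin{align*}
f_1&=\tilde f(\tilde u,z)1_{z_1>r},&f_2&=f(u,z)1_{z_1\leq r},\\
f_3&=\tilde f(\tilde u,z)1_{z_1\leq r},&f_4&=f(u,z)1_{z_1>r}.
\end{align*}
The marginal densities at $\tilde u$ and $u$ are almost surely positive and finite. Dividing by them, we find that the conditional distribution functions of $z_1$ satisfy $(1-\tilde\Psi(r))\Psi(r)\leq\tilde\Psi(r)(1-\Psi(r))$, that is, $\Psi\leq\tilde\Psi$. So the quantiles are ordered, and induction over the coordinates proves the claim.

\section{Proof of proposition~\ref{prop:estimates}}\label{app:estimates}

\emph{Part (a).} We begin with the Laguerre case of the Cauchy two-matrix model, in the variables of section~\ref{sec:recall}. Condition on the smallest eigenvalues $X_1$ and $Y_1$. The other $X_j$ then carry the weight
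\[
X^{a+1}\e^{-X}\,\frac{(1-X_1/X)_+^2}{1+Y_1/X},
\]
and the last factor is non-decreasing in $X$. The analogous statement holds for the $Y_j$. By proposition~\ref{prop:order} these particles dominate those of the model with parameters $(N-1,a+1,b+1)$. Using $\e^{h/(1+\xi)}\leq1+\e^h/\xi$ and Eq.~\eqref{charpol}, we obtain for large $N$
\begin{align*}
\E\exp\Big[\sum_j\frac h{1+N^2X_j}\Big]&\leq\e^h\,{}_2F_2\left(\left.{1-N,\ a+b+N+1\atop a+b+2,\ a+1}\right|-\frac{\e^h}{N^2}\right)\\
&\leq\e^h\sum_{j\geq0}\frac{(3\e^h)^j}{j!\,(a+b+2)_j(a+1)_j}<\infty.
\end{align*}
The same holds for the $Y_j$, and the Cauchy--Schwarz inequality gives (a). The Laguerre case of the Bures ensemble follows from Eq.~\eqref{square}.

For general potentials apply theorem~\ref{thm:coupling} with $\varepsilon=\kappa$. On the good event $\xi^\Lag_{s,i}\leq2\xi_{s,i}$ for $i\leq\delta N$. The terms of $S$ decrease with $i$, so $S(\xi)\leq(4/\delta)S(\xi^\Lag)$ there for large $N$. Since $S\leq2N$, the exceptional event contributes at most $\e^{2hN-\gamma N^2}$.

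For the fixed trace measure, the event $\{\mathcal T\leq N\}$ is independent of $z$ and has probability at least $1/2$ for large $N$. On it $S(\xi)\leq2S(\xi^\Lag)$ by Eq.~\eqref{radial}. Hence $\E\,\e^{hS(\xi)}\leq2\,\E\,\e^{2hS(\xi^\Lag)}$.

\emph{Part (b).} Drop the ordering of the particles and single out $k$ of them, with positions $\zeta\in B=[1/R,R]^k$. Write the other positions as $\tau y_j$. Without a trace condition we take $\tau=1$. With it we take $\tau=1-2N^{-4}\sum_i\zeta_i$, so that $y$ ranges over the fixed simplex $\sum y_j=N^4/2$. For large $N$ we have $1/2\leq\tau\leq1$, and the derivatives of $\tau y_j\pm\zeta_i$ with respect to $\zeta$ are bounded by $2$ in modulus.

For fixed $y$ we factorize the joint density as $\mathsf p(\zeta,y)=P(\zeta)\e^{g(\zeta)}$. The polynomial $P\geq0$ collects the factors $(\zeta_i-\zeta_l)^2$ and those factors $(\tau y_j-\zeta_i)^2$ for which $y_j\leq4R$. Its degree is at most $\Lambda=C(1+S(y))$, where $C$ does not depend on $N$ or $y$. After enlarging $C$, the function $g$ is Lipschitz on $B$ with constant $\Lambda$. Indeed, each remaining factor that couples $\zeta$ to $y_j$ contributes $O(1/(1+y_j))$. The powers of $\zeta_i$ and of $\zeta_i+\zeta_l$ contribute $O(1)$. The potentials contribute $O(N^{-2})$, and so does the power $\tau^{O(N^2)}$ coming from the Jacobian and from homogeneity.

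By Markov's inequality for polynomials, $|\nabla P|\leq C\Lambda^2\max_BP$ on $B$. So $P$ exceeds half of its maximum on a subset of $B$ of volume at least $\Lambda^{-2k}/C$, and $\max_BP\leq C\Lambda^{2k}\int_BP$. It follows that both the maximum and the Lipschitz constant of $\mathsf p(\cdot,y)$ on $B$ are at most
\[
\e^{C'(1+S(y))}\int_B\mathsf p(\zeta,y)\,d\zeta.
\]
Integrate over $y$ and multiply by the number of ways to choose the $k$ particles. The full configuration $\xi=(\zeta,\tau y)$ satisfies $S(y)\leq S(\xi)$, and it has at most $(1+R)S(\xi)$ points in $[1/R,R]$. Therefore the maximum and the Lipschitz constant of the correlation function on $B$ are at most
\[
\E\big[((1+R)S(\xi))^k\,\e^{C'(1+S(\xi))}\big],
\]
which is bounded by (a).

\emph{Part (c).} By Eqs.~\eqref{coupling} and \eqref{radial} it suffices to treat $\xi^\Lag$. Condition on the points $y_j>1$ and on the numbers $n=(n_s)$ of points in $(0,1]$, and put $|n|=\sum n_s$. The latter points have a density proportional to $D_n\prod w_s$. Here $w_s(\xi)$ is the product of $\e^{-\xi/N^2}$ and of factors $(1-\xi/y_j)^2$ and $(1+\xi/y_j)^{-1}$. Thus $w_s\leq1$ on $(0,1]$, and $w_s\geq\e^{-C(1+S(y))}$ on $(0,1/2]$. For $n\neq0$ the conditional probability of a point in $(0,\varepsilon]$ is then at most
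\[
\e^{C|n|(1+S(y))}\ \frac{\int_{(0,1]^{|n|}}1_{\min\xi\leq\varepsilon}\,D_n(\xi)\,d\xi}{\int_{(0,1/2]^{|n|}}D_n(\xi)\,d\xi}.
\]
Since $D_n$ is integrable on bounded sets, this tends to zero with $\varepsilon$, uniformly in $N$ as long as $|n|$ and $S(y)$ stay bounded. Both are at most $2S(\xi^\Lag)$, which is tight by (a).

\end{document}
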